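\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,parskip}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Af}{\mathbb{A}_f}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\Cb}{{\rm (C$^\flat$)}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\trd}{trd}
\DeclareMathOperator{\nrd}{nrd}
\DeclareMathOperator{\disc}{disc}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Question}[Theorem]{Question}

\begin{document}

\title{Uniform isogeny bounds and Coleman's conjecture}
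\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the uniform isogeny conjecture for abelian varieties is equivalent to Coleman's conjecture on endomorphism rings, up to the Hasse invariants of the factors of type IV. A uniform bound for the number of principally polarised varieties in an isogeny class is equivalent to Coleman's conjecture in full. As an application, the uniform isogeny conjecture implies the conjectures of Shafarevich and V\'arilly-Alvarado for all K3 surfaces.
\end{abstract}

\section*{Introduction}

This paper addresses the question of what it would take to extend the isogeny theorems of Mazur and Kenku to all dimensions. An isogeny class of elliptic curves over $\Q$ has at most eight members, and any two are linked by an isogeny of degree at most $163$ \cite{Ke}. By Faltings \cite{F}, every isogeny class of abelian varieties over a number field is finite. The \emph{uniform isogeny conjecture} predicts that its members are linked by isogenies whose degrees are bounded in terms of the dimension and the degree of the field.

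Coleman's conjecture predicts that only finitely many endomorphism rings occur once these two numbers are fixed (cf.~\cite{BFGR}). R\'emond showed that it implies the uniform isogeny conjecture, which in turn bounds torsion \cite{R}. Orr, Skorobogatov and Zarhin derived from Coleman's conjecture the uniformity conjectures for N\'eron-Severi lattices of K3 surfaces and for Brauer groups \cite{OSZ}. Gaudron and R\'emond control all isogenies in a class by the discriminant of one endomorphism ring \cite{GR}. These results all lead from endomorphisms to the other invariants. We are not aware of a converse in the literature. The difficulty is that a large discriminant need not cause any isogenies: think of real multiplication by a field of class number one.

Our main result determines the exact strength of the uniform isogeny conjecture:

\textbf{Theorem \ref{T:main}}\\
{\sl The uniform isogeny conjecture holds if and only if, in each dimension and degree, the endomorphism rings have bounded index in a maximal order, and the endomorphism algebras have only finitely many centres and finitely many simple factors of types I, II and III.}

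This falls short of Coleman's conjecture only by the Hasse invariants in type IV, which first appear in dimension $8$. We do not bound these invariants from the unpolarised conjecture. They are recovered by counting principally polarised varieties, and then the equivalence is complete (Thm.~\ref{T:pol}). They are not needed for K3 surfaces or Brauer groups (Thm.~\ref{T:K3}). We prove implications between the conjectures; the conjectures themselves remain open.

After some preliminaries (Sect.~\ref{s:prel}) we state all results in section \ref{s:results}. Sections \ref{s:twist} to \ref{s:pol} prove the equivalences. The applications follow in sections \ref{s:K3} and \ref{s:Br}. We end with a comment on type IV.

\section{Orders and isogeny classes}\label{s:prel}

Here we fix notation and collect standard facts. For orders we refer to \cite{Re} and \cite{V}.

Throughout, $A$ is an abelian variety of dimension $g$ over a number field $K$ of degree $d$, with absolute Galois group $\Gamma$. Homomorphisms and polarisations are defined over $K$, and $\bar A$ denotes the base change to $\bar K$. A quantity is \emph{bounded} if it has a bound depending only on $g$ and $d$. A prime is \emph{large} if it exceeds a suitable such bound. All endomorphisms of $\bar A$ are defined over an extension of bounded degree \cite{Si}.

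A simple factor of $\End^0(A)=\End(A)\otimes\Q$ has as centre a totally real field (types I, II, III) or a CM-field (type IV). We say that $A$ is \emph{of the first kind} if type IV does not occur.

Let $R$ be an order in a semisimple $\Q$-algebra $D$. We write $\delta(R)$ for the absolute discriminant of the form $\trd(xy)$, where $\trd:D\to\Q$ is the reduced trace. If $D$ is central simple of degree $m$ over $F$, with local indices $d_\p$, then a maximal order $\OO$ has
\begin{equation}\label{eq:disc}
\delta(\OO)=|d_F|^{m^2}\prod_\p (N\p)^{m^2(1-1/d_\p)}.
\end{equation}
Hence only finitely many algebras contain an order of given rank and discriminant. Each has finitely many conjugacy classes of maximal orders. Thus orders of bounded rank and discriminant fall into finitely many isomorphism classes.

With a hat denoting $\otimes\hat\Z$, the class number of $R$ is
\[
h(R)=\#\,(D^*\backslash \hat D^*/\hat R^*).
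\]
Let $n(A)$ be the number of isomorphism classes of abelian varieties isogenous to $A$. These classes correspond to the $\End^0(A)^*$-orbits of $\Gamma$-stable $\hat\Z$-lattices in $\hat T(A)\otimes\Q$, where $\hat T(A)=\prod_\ell T_\ell(A)$. The endomorphism ring is the ring of multipliers of the lattice in $\End^0(A)$. In particular, every maximal order of $\End^0(A)$ occurs in the isogeny class, and
\begin{equation}\label{eq:h}
n(A)\geq h(\End(A)).
\end{equation}

\begin{Theorem}[Faltings \cite{F}]\label{T:F}
The $\Gamma$-module $V_\ell(A)$ is semisimple, and $\End_\Gamma(T_\ell(A))=\End(A)\otimes\Z_\ell$.
\end{Theorem}

\section{Statement of the results}\label{s:results}

We shall compare the following conjectures. Each is asserted for all $g$ and $d$.
\begin{enumerate}
\item[(C)] Only finitely many rings occur as $\End(A)$.
\item[(I)] If $B$ is isogenous to $A$, then there is an isogeny $A\to B$ of bounded degree.
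\item[(N)] The number $n(A)$ is bounded.
\item[(P)] The principally polarised abelian varieties $(B,\lambda)$ with $B$ isogenous to $A$ form a bounded number of isomorphism classes.
\end{enumerate}
Conjecture (C) is Coleman's. It is equivalent to its analogue for $\End(\bar A)$ by \cite[Thm.~3.4]{OSZ}. Conjecture (I) is the uniform isogeny conjecture, and it clearly implies (N). Finally, \Cb\ denotes the following weakening of (C):
\begin{enumerate}[(a)]
\item $\End(A)$ has bounded index in a maximal order,
\item only finitely many algebras occur as the centre of $\End^0(A)$,
\item only finitely many algebras of type I, II or III occur as simple factors of $\End^0(A)$.
\end{enumerate}

\begin{Theorem}\label{T:main}
Conjecture {\rm (I)} is equivalent to \Cb.
\end{Theorem}

Without type IV, it is even enough to count the isogeny class:

\begin{Theorem}\label{T:first}
Restricted to abelian varieties of the first kind, {\rm (C), (I)} and {\rm (N)} are equivalent.
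\end{Theorem}

\begin{Theorem}\label{T:pol}
Conjecture {\rm (P)} is equivalent to {\rm (C)}.
\end{Theorem}

We will also see that each conjecture is equivalent to its special case $K=\Q$. The next result concerns the conjectures of Shafarevich \cite{Sha} and V\'arilly-Alvarado \cite{VA}.

\begin{Theorem}\label{T:K3}
Assume {\rm (I)}. Let $X$ run through the K3 surfaces over number fields of degree $d$.
\begin{enumerate}[(i)]
\item Only finitely many lattices occur as $\NS(\bar X)$.
\item The groups $\Br(\bar A)^\Gamma$ and $\Br(\bar X)^\Gamma$ have bounded order.
\end{enumerate}
\end{Theorem}

\begin{Corollary}
Assume {\rm (I)}. For $g\leq 7$ and any $d$, only finitely many rings occur as $\End(\bar A)$. Moreover, only finitely many fields of each degree are coefficient fields of newforms of weight $2$.
\end{Corollary}

\begin{proof}
Consider a simple complex abelian variety of type IV, with centre of degree $2e$ and index $m$. Its dimension is divisible by $em^2$. In dimension at most $7$, this leaves $m=1$, or fourfolds with $e=1$ and $m=2$. The latter do not exist by Shimura \cite[Thm.~5]{Shi}. Hence \Cb\ gives the first claim. The second follows from (b), applied to the abelian varieties over $\Q$ attached to the newforms.
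\end{proof}

The proofs follow one principle. The class number in (\ref{eq:h}) can stay small when there are many units, so we remove the units. In section \ref{s:twist}, a twist by the quaternion group makes every algebra of type I or II totally definite. Section \ref{s:alg} then bounds the algebras, and section \ref{s:main} completes Theorem \ref{T:main}. Section \ref{s:ring} bounds the orders for Theorem \ref{T:first}. In section \ref{s:pol}, a polarisation takes the place of the twist.

\section{Two twists}\label{s:twist}

This section provides two constructions. Both use the familiar twists of a power of $A$ by an integral Galois representation. Howe applied such twists to obstruct principal polarisations \cite{H}. Our first lemma reduces everything to $\Q$.

\begin{Lemma}\label{L:Q}
There is a quadratic character $\chi$ of $\Gamma$ such that the functor $X\mapsto\Res_{K/\Q}(X^\chi)$ is fully faithful on the isogeny class of $A$.
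\end{Lemma}

\begin{proof}
Choose an odd prime $p$ which splits completely in $K$, such that $A$ has good reduction above $p$. Let $\chi$ ramify at exactly one prime above $p$. Over $\bar\Q$, the variety $\Res(X^\chi)$ is the product of the conjugates of $X^\chi$. A suitable inertia group at $p$ acts by $-1$ on the $\ell$-adic Tate module of the factor $X^\chi$ (for $\ell\neq p$), and trivially on those of the other factors.

A homomorphism $\Res(X^\chi)\to\Res(Y^\chi)$ therefore maps $X^\chi$ to $Y^\chi$. Since Galois permutes the factors transitively, it is the Weil restriction of this component. Finally, $\Hom(X^\chi,Y^\chi)=\Hom(X,Y)$.
\end{proof}

The functor multiplies dimensions by $d$ and raises degrees of isogenies to the $d$-th power. Hence each of (C), \Cb, (I), (N) follows from its case $K=\Q$. The same holds within the varieties of the first kind.

For the second twist, let $K'$ be the field of definition of $\End(\bar A)$. The quaternion group $Q_8$ has a regular realisation over $\Q(t)$. By Hilbert irreducibility there is a $Q_8$-extension of $K$ which is linearly disjoint from $K'$. Through this extension, $\Gamma$ acts by left multiplication on the ring $\HH=\Z[i,j,k]$ of Lipschitz quaternions. For an isogeny factor $X$ of $A$, let $X^\sharp=X\otimes\HH$ be the corresponding twist of $X^4$.

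\begin{Lemma}\label{L:sharp}
For isogeny factors $X,Y$ of $A$, we have $\Hom(X^\sharp,Y^\sharp)=\Hom(X,Y)\otimes\HH^{\rm op}$. For odd $\ell$,
\[
T_\ell(X^\sharp)\cong (T_\ell(X)\otimes U)^2,
\]
where $U=\Z_\ell^2$ carries the two-dimensional representation of $Q_8$.
\end{Lemma}

\begin{proof}
The geometric homomorphisms form the group $\Hom(\bar X,\bar Y)\otimes\End_\Z(\HH)$. Here $\Gamma$ acts through all of ${\rm Gal}(K'/K)\times Q_8$. Taking invariants gives the first claim. The second holds because $\HH\otimes\Z_\ell\cong M_2(\Z_\ell)$.
\end{proof}

Let $X$ be a simple factor of $A$ with totally real centre $F$. We define its \emph{definite companion} $B$ as follows. In type III, let $B=X$. In types I and II, let $B$ be a simple factor of $X^\sharp$. The Brauer class of $\End^0(B)$ then has order two and is non-trivial at all real places. So $\End^0(B)$ is always a totally definite quaternion algebra over $F$.

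\section{The endomorphism algebra}\label{s:alg}

We now bound the algebras by comparing (\ref{eq:h}) with the growth of class numbers.

\begin{Proposition}\label{P:alg}
Conjecture {\rm (N)} implies {\rm (b)} and {\rm (c)}. For {\rm (c)}, it suffices to assume {\rm (N)} for varieties of the first kind.
\end{Proposition}

\begin{proof}
We may take $A$ simple. Suppose that the centre $F$ is totally real of degree $m$, and let $B$ be the definite companion. For a maximal order $\OO\subset\End^0(B)$, Eichler's mass formula \cite[Ch.~26]{V} gives
\[
n(B)\geq h(\OO)\geq \frac{2\,\zeta_F(2)}{(2\pi)^{2m}}\;h_F\; d_F^{3/2}\prod_{\p\text{ ramified}}(N\p-1).
\]
Since $\dim B\leq 4g$, this leaves finitely many algebras $\End^0(B)$. The Brauer class of $\End^0(A)$ is that of $\End^0(B)$, or differs from it by that of $\HH\otimes F$. This proves (c).

Suppose that the centre is a CM-field $E$. The reduced norm maps the class set of a maximal order onto $Cl(E)$. Thus $h_E\leq n(A)$. There are only finitely many CM-fields of given degree and class number \cite{St}. This proves (b).
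\end{proof}

\section{Isogenies of bounded degree}\label{s:main}

With Proposition \ref{P:alg} at hand, we can prove Theorem \ref{T:main}.

Assume (I). Then (N) holds, and so do (b) and (c). Choose an isogeny $\varphi:A\to A'$ of bounded degree $m$ such that $\End(A')$ is maximal. Then $\End(A)$ contains $m\,\varphi^{-1}\End(A')\varphi$, which gives (a). For the converse we refine R\'emond's implication from \cite{R}:

\begin{Proposition}\label{P:conv}
Conjecture \Cb\ implies {\rm (I)}. This remains true if both are restricted to varieties of the first kind.
\end{Proposition}

\begin{proof}
Let $A,B$ be isogenous. By (a), there are a maximal order $\OO$ and a bounded $m$ with $m\OO\subset\End(A\times B)\subset\OO$. Let $e\in\OO$ be the projector onto $A$. The lattice $\OO\cdot\hat T(A\times B)$ splits under $e$. After changing $A$ and $B$ by isogenies of bounded degree, we may therefore assume $\End(A\times B)=\OO$.

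The right $\OO_\ell$-lattices $e\OO_\ell$ and $(1-e)\OO_\ell$ are rationally isomorphic. As $\OO_\ell$ is maximal, they are isomorphic \cite[\S 18]{Re}. Hence $\Hom(A,B)\otimes\Z_\ell$ contains an isomorphism of Tate modules for every $\ell$. So $B$ corresponds to a lattice $x\,\hat T(A)$ with $x\in\hat D^*$, where $D=\End^0(A)$. Only the class of $x$ for the maximal order $R=e\OO e$ matters. It suffices to represent this class by some $x\in\hat R$ of bounded norm, for then $x\,\hat T(A)$ has bounded index in $\hat T(A)$.

We treat each simple factor of $D$ separately. In types I, II and III, condition (c) leaves finitely many maximal orders, each with finitely many classes. In type IV, Eichler's theorem identifies the class set with $Cl(E)$ through the reduced norm, where $E$ is the centre \cite[\S\S 34, 35]{Re}. By (b), every class of $E$ contains an integral ideal of bounded norm. This ideal is generated by the reduced norm of an element of $\hat R\cap\hat D^*$.
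\end{proof}

\section{The endomorphism ring}\label{s:ring}

This section proves Theorem \ref{T:first}. In view of Propositions \ref{P:alg} and \ref{P:conv}, we only have to derive (a) from (N) for varieties of the first kind. As in \cite{OSZ}, we study the image $\Lambda$ of $\Z_\ell[\Gamma]$ in $\End(T_\ell(A))$. By Theorem \ref{T:F}, this is an order in a semisimple algebra.

Choose a maximal order $\Lambda'\supset\Lambda$, and let $\ell^{e}$ be the exponent of $\Lambda'/\Lambda$. Put $T=T_\ell(A)$ and $T'=\Lambda'T$, so that $\ell^eT'\subset T\subset T'$. The order $\End_\Gamma(T')$ is maximal, and
\[
\ell^e\End_\Gamma(T')\subset\End(A)\otimes\Z_\ell .
\]
Thus (a) follows if $e$ is bounded for all $\ell$ and zero for large $\ell$.

\subsection{A bound at every prime}

\begin{Lemma}\label{L:e}
For any $A$ and $\ell$, we have $e<n(A^{2g})$. Under {\rm (I)}, even $\ell^e$ is bounded.
\end{Lemma}

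\begin{proof}
The left module $\Lambda\otimes\Q$ is a direct summand of $\End(V_\ell(A))\cong V_\ell(A^{2g})$. Choose a $\Lambda'$-stable lattice $W$ in a complement, and let
\[
L_j=(\Lambda+\ell^j\Lambda')\oplus W\qquad(0\leq j\leq e).
\]
The ring of multipliers of $L_j$ in $\Lambda\otimes\Q$ is the order $\Lambda+\ell^j\Lambda'$. These orders are distinct, so the $\Gamma$-modules $L_j$ are pairwise non-isomorphic. This gives the first claim.

An isogeny of degree $m$ between the varieties attached to $L_0$ and $L_e$ yields a $\Lambda'$-stable lattice between $mL_e$ and $L_e$. Hence $m\Lambda'\subset\Lambda$, that is, $\ell^e\mid m$.
\end{proof}

\subsection{Large primes}

For the rest of this section we assume (N) for varieties of the first kind. Their endomorphism algebras lie in a finite list in each dimension and degree. At a large prime, these algebras are therefore split with unramified centre.

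\begin{Lemma}\label{L:proj}
Let $X=B\times Y$ be of the first kind and of bounded dimension over $K$. Assume that $\Hom(B,Y)=0$ and that $D=\End^0(B)$ is a totally definite quaternion algebra. Let $\ell$ be large, and let $L\subset V_\ell(X)$ be a $\Gamma$-stable lattice. Then the image of $\End_\Gamma(L)$ in $D\otimes\Q_\ell$ is a maximal order.
\end{Lemma}

\begin{proof}
Choose $X'$ isogenous to $X$ with Tate module $L$. Let $R$ be the image of $\End(X')$ in $D$. Then $h(R)\leq h(\End(X'))\leq n(X)$. Let $\OO\supset R$ be a maximal order and $F$ the centre of $D$. The group $\hat\OO^*$ is a union of at most $n(X)$ double cosets $\OO^*x\hat R^*$. Hence
\[
[\hat\OO^*:\hat\OO_F^*\hat R^*]\leq n(X)\,[\OO^*:\OO_F^*].
\]
The last index is finite since $D$ is totally definite. It is bounded since $\OO$ lies in a finite list.

So $\OO_{F,\ell}^*R_\ell^*$ has index less than $\ell$ in $\OO_\ell^*\cong GL_2(\OO_{F,\ell})$. It thus contains every pro-$\ell$ subgroup, hence the elementary matrices, and hence $SL_2(\OO_{F,\ell})$. Its commutators lie in $R_\ell^*$. For $\ell\geq5$, every elementary matrix is the commutator of ${\rm diag}(2,1/2)$ with an elementary matrix. So $R_\ell$ contains all elementary matrices, and these generate the ring $M_2(\OO_{F,\ell})$.
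\end{proof}

\begin{Proposition}\label{P:large}
If $A$ is of the first kind and $\ell$ is large, then $\Lambda$ is a maximal order.
\end{Proposition}

\begin{proof}
Let $A_i$ be the distinct simple factors of $A$, with definite companions $B_i$. Let $V_a$ be the distinct irreducible constituents of $V_\ell(A)$. Each belongs to exactly one $A_i$. Its endomorphism algebra is an unramified field $F_a$, with integers $\OO_a$ and residue field $k_a$. Fix a $\Gamma$-stable $\OO_a$-lattice $T_a\subset V_a$, and write $\bar T_a=T_a/\ell T_a$. Put $U_i=\Z_\ell$ in type III and $U_i=U$ otherwise. By Lemma \ref{L:sharp} and Theorem \ref{T:F},
\[
V_\ell(B_i)=\bigoplus_a(V_a\otimes U_i)^2,\qquad \End^0(B_i)\otimes\Q_\ell=\prod_aM_2(F_a),
\]
where $a$ runs through the constituents belonging to $A_i$.

Let $W\subset V_a^2$ be a $\Gamma$-stable lattice. We complete $W\otimes U_i$ by lattices in the other summands and apply Lemma \ref{L:proj} to $B_i$. Then $W$ is stable under a maximal order $\End_{\OO_a}(P)$, where $P$ is a lattice in $F_a^2$. By Morita equivalence,
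\begin{equation}\label{eq:W}
W=T''\otimes_{\OO_a}P\quad\text{for some $\Gamma$-stable $\OO_a$-lattice } T''\subset V_a.
\end{equation}
We establish three properties.

\emph{The module $\bar T_a$ is simple.} Let $S\subset V_a$ be any $\Gamma$-stable lattice. Apply (\ref{eq:W}) to $W=T_a\oplus S$ and intersect with the two summands. This shows that $T_a$ and $S$ are both $\ell$-power multiples of $T''$.

\emph{We have $\End_\Gamma(\bar T_a)=k_a$.} Given an endomorphism $\varphi$, let $W\subset T_a^2$ be the preimage of its graph. By (\ref{eq:W}) and the previous step, $W=T_a\otimes P$ with $\ell\OO_a^2\subset P\subset\OO_a^2$. So the graph is the tensor product of $\bar T_a$ with a line in $k_a^2$. Thus $\varphi\in k_a$.

\emph{The modules $\bar T_a$ are pairwise non-isomorphic.} Suppose that $\varphi:\bar T_a\to\bar T_b$ is an isomorphism with $a\neq b$. Let $a$ belong to $A_i$ and $b$ to $A_j$. If $i=j$, take $Y=0$. Otherwise take $Y=A_j$ if $U_i=\Z_\ell$, and $Y=A_j^\sharp$ if $U_i=U$. Then $\Hom(B_i,Y)=0$. The module $V_\ell(B_i\times Y)$ has the direct summand $(V_a^2\oplus V_b)\otimes U_i$, and $V_a^2\otimes U_i$ is a full isotypic component. Let $L$ be the direct sum of
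\[
\{(x_1,x_2,y)\in T_a^2\oplus T_b:\ \varphi(\bar x_1)=\bar y\}\otimes U_i
\]
with a $\Gamma$-stable lattice in a complement. The ring $\End_\Gamma(L)$ preserves both the intersection of $L$ with this isotypic component and the projection of $L$ onto it. These lattices are $(\ell T_a\oplus T_a)\otimes U_i$ and $T_a^2\otimes U_i$. No maximal order of $M_2(F_a)$ preserves both. This contradicts Lemma \ref{L:proj}.

By the density theorem, $\Lambda$ surjects onto $\prod_a\End_{k_a}(\bar T_a)$. Nakayama's lemma gives $\Lambda=\prod_a\End_{\OO_a}(T_a)$.
\end{proof}

Lemma \ref{L:e} and Proposition \ref{P:large} give (a). Theorem \ref{T:first} follows.

\section{Polarisations}\label{s:pol}

Next we prove Theorem \ref{T:pol}. Principal polarisations have been counted through class numbers and mass formulas by Lange \cite{L} and by Lipnowski and Tsimerman \cite{LT}, among others. Closest to our purpose is the preprint \cite{SU}. It uses Lange's count on a product of two isogenous elliptic curves to obtain conditional bounds for prime isogeny degrees. We need an estimate for arbitrary orders. The method is the volume argument familiar from Borel and Prasad \cite{BP}.

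\begin{Proposition}\label{P:mass}
There is a constant $c(g)>0$ with the following property. If $A$ is principally polarised, then $A^3$ has at least $c(g)\,\delta(\End(A))$ non-isomorphic principal polarisations.
\end{Proposition}

\begin{proof}
Let $R=\End(A)$ and $\delta=\delta(R)$. Extend the Rosati involution $\dagger$ to $S=M_3(R)$ by conjugate transposition. The principal polarisations of $A^3$ correspond to the positive elements $u=u^\dagger\in S^*$. Isomorphism corresponds to the relation $u\sim t^\dagger ut$ with $t\in S^*$.

Let $Z$ be the centre of $S_\Q$ and $\nrd$ the reduced norm to $Z$. Define an algebraic group over $\Q$ by
\[
G=\{x\in S_\Q:\ x^\dagger x=1,\ \nrd(x)=1\}.
\]
It is a product of Weil restrictions of special orthogonal, symplectic and special unitary groups. So $G$ is connected and semisimple, and $G(\R)$ is compact. Each factor has Tamagawa number $1$ or $2$ \cite{W}, \cite{Ko}. Let $C=\prod_p C_p=G(\Af)\cap\hat S^*$, and let $h$ be the number of double cosets in $G(\Q)\backslash G(\Af)/C$.

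\emph{From double cosets to polarisations.} Fix representatives $x$ of the double cosets. Strong approximation for the norm one group of $M_3(R_\Q)$ gives $x=bs$, where $b\in S_\Q^*$ and $s\in\hat S^*$ have reduced norm one. Then $u=b^\dagger b=(ss^\dagger)^{-1}$ lies in $S^*$ and is positive.

Suppose that $x'=b's'$ leads to $u'=t^\dagger ut$. The element $\gamma=btb'^{-1}$ satisfies $\gamma^\dagger\gamma=1$ and $\gamma x'\in x\hat S^*$. Its reduced norm $\zeta=\nrd(t)$ is a unit with $\zeta\bar\zeta=1$, hence a root of unity in $Z$. If $x''$ and $\gamma''$ give the same $\zeta$, then $\gamma''^{-1}\gamma\in G(\Q)$, so $x'$ and $x''$ lie in the same double coset. As $Z$ has boundedly many roots of unity, it suffices to prove $h\geq c(g)\,\delta$.

The Lie algebra $\mathfrak g$ consists of the skew elements with reduced trace zero over $Z$. Let $\omega$ be the invariant form of top degree with value $\pm1$ on a basis of $\mathfrak g_\Z=\mathfrak g\cap S$. For the measures $|\omega|$ we have
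\begin{equation}\label{eq:tam}
1\leq h\cdot{\rm vol}(G(\R))\prod_p{\rm vol}(C_p).
\end{equation}

\emph{The real place.} The form $\trd(xy^\dagger)$ is positive definite and integral on $S$. The lattice $\mathfrak g_\Z$ is the orthogonal sum of its diagonal part and three copies of $R$ with the form $2\trd(xy^\dagger)$. So its determinant is at least $\delta^3$. The real algebra $S_\R$ with its positive involution belongs to a finite list. The Riemannian volume of $G(\R)$ is therefore bounded, and ${\rm vol}(G(\R))\leq c_1\delta^{-3/2}$.

\emph{Good primes.} If $p\nmid2\delta$, then $S_p$ is a separable $\Z_p$-algebra, and the above equations define a semisimple group scheme. By the order formula for finite reductive groups,
\[
{\rm vol}(C_p)=\#G(\F_p)\,p^{-\dim G}\leq(1+p^{-2})^{\dim G}.
\]
The product over these primes is bounded.

\emph{All primes.} We bound ${\rm vol}(C_p)$ independently of $p$, in the manner of Oesterl\'e \cite{Oe}. Identify $S_p$ with $\Z_p^r$, and let $m=\dim G$. At $x\in C_p$, the tangent space meets $S_p$ in the primitive lattice $x\,\mathfrak g_\Z\otimes\Z_p$. Some coordinate projection $\pi:\Z_p^r\to\Z_p^m$ maps this lattice isomorphically onto $\Z_p^m$. On the open subset of $C_p$ where a given $\pi$ does so, $|\omega|$ is the pull-back of the Haar measure. On this subset, a fibre of $\pi$ consists of isolated solutions of equations of bounded degree. By B\'ezout's theorem it has bounded size. Summing over $\pi$ gives ${\rm vol}(C_p)\leq c_2$.

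Let $\nu$ be the number of prime divisors of $2\delta$. Then (\ref{eq:tam}) yields $h\geq c_3\,\delta^{3/2}c_2^{-\nu}\geq c_4\,\delta$. All constants depend only on $g$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:pol}]
Assume (P), if only over $\Q$. For $A$ over $\Q$, the variety $X=(A\times A^\vee)^4$ is principally polarised by Zarhin's trick. Proposition \ref{P:mass} bounds $\delta(\End(X))$. The ring $\End(A)$ has the form $e\End(X)e$ for an idempotent $e$. It is an orthogonal direct summand for the trace form, so its discriminant is bounded as well. With Lemma \ref{L:Q}, this gives (C).

Conversely, (C) implies (N) by Proposition \ref{P:conv}. It remains to bound the number of principal polarisations on a principally polarised $B$. This number is finite \cite{NN} and depends only on the pair $(\End(B),\dagger)$. The integral positive form $\trd(xy^\dagger)$ has bounded determinant, so $\End(B)$ has a basis with bounded Gram matrix. The associated norm is submultiplicative and $\dagger$-invariant. Hence the structure constants and the matrix of $\dagger$ are bounded, and only finitely many pairs occur.
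\end{proof}

\section{N\'eron-Severi lattices}\label{s:K3}

We turn to Theorem \ref{T:K3} (i). The starting point is the uniform Kuga-Satake construction used in \cite{She}, \cite{OS} and \cite{OSZ}. The new issue is that Kuga-Satake varieties can have factors of type IV.

Let $\Sigma$ be the even unimodular lattice of signature $(2,26)$. Let $H$ be its Clifford algebra, with $x^2=(x,x)/2$. A Hodge structure of K3 type on $\Sigma$ induces one of weight one on $H$, through left multiplication.

\begin{Proposition}[cf.~\cite{OS}, \cite{OSZ}]\label{P:KS}
Let $X$ be a K3 surface over a number field of degree $d$. Its transcendental lattice $T$ admits a primitive embedding into $\Sigma$ with the following property: the induced Hodge structure $H$ belongs to an abelian variety $A$ over a number field of bounded degree.
\end{Proposition}

We recall the reason. The primitive cohomology of a polarisation of $X$ embeds primitively into $\Sigma$, and its discriminant kernel extends to $\Sigma$. The period map is defined over $\Q$ on a double cover of the moduli space \cite{MP}. So $X$ gives a point of degree at most $2d$ on the Shimura variety of $SO(\Sigma)$. A fixed finite cover of this variety carries the Kuga-Satake abelian scheme.

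Now assume (I), hence \Cb. After a bounded extension, $R=\End(A)$ is the ring of Hodge endomorphisms of $H$. The lattice of Hodge classes in $\Sigma$ is $N=T^\perp$, and
\[
|\disc N|=|\disc T|=|\disc\NS(\bar X)|.
\]
There are finitely many lattices of given rank and discriminant, so we have to bound this number.

Left multiplication embeds $\Sigma$ into $\End(H)$ as a Hodge structure of weight zero. In particular, $N\subset R$. The trace form of $\End(H)$ restricts to $2^{27}(x,y)$ on $\Sigma$. As $\Sigma$ is unimodular, orthogonal projection maps $R$ into $2^{-27}N$. Thus $\disc N$ divides a bounded multiple of $\delta(R)$. By (a), (b) and (\ref{eq:disc}), the valuation
\[
s=v_\ell(\disc N)
\]
is bounded for every $\ell$. It remains to show that $s=0$ for large $\ell$.

For large $\ell$, the order $\OO=R\otimes\Z_\ell$ is maximal with unramified centre. Write $\OO=\prod\OO_a$ according to the simple factors of $\OO\otimes\Q$. Let $d_a$ be their indices and $J_a$ the radicals, so that $J_a^{d_a}=\ell\OO_a$.

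\begin{Lemma}\label{L:index}
If $\ell$ is large, then $s<d_a$ for every $a$.
\end{Lemma}

\begin{proof}
On $\OO_a$, the trace form is a unit multiple of the reduced trace form. The dual lattice of $\OO$ is therefore $\OO^\vee=\prod J_a^{1-d_a}$ \cite[\S 20]{Re}. Hence $\ell\OO^\vee=J:=\prod J_a$.

Choose an orthogonal basis $x_i$ of $N\otimes\Z_\ell$. This lattice is an orthogonal summand of $\OO$, so $x_i/(x_i,x_i)\in\OO^\vee$. It follows that $v_\ell((x_i,x_i))\leq1$, and that $x_i\in J$ in the case of equality. Equality holds for exactly $s$ vectors, say $x_1,\dots,x_s$.

These vectors generate a local $\Z_\ell$-algebra $C$, since its reduction is an exterior algebra. They extend to a basis of $\Sigma\otimes\Z_\ell$, so $H\otimes\Z_\ell$ is a free $C$-module. The part $H_a$ belonging to $\OO_a$ is a non-zero direct summand, hence also free over $C$. In particular, $x_1\cdots x_sH_a\not\subset\ell H_a$. Since $x_1\cdots x_s\in J^s$, we obtain $s<d_a$.
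\end{proof}

\begin{Lemma}\label{L:KS}
At least one of the following holds:
\begin{enumerate}[(1)]
\item Some simple factor of $\End^0(A)$ is a matrix algebra over a field.
\item The centre of $\End^0(A)$ is $\Q$.
\item All local indices of $\End^0(A)$ are at most $2$, and its centre contains a square root of $\pm\disc T$ or $\pm2\disc T$.
\end{enumerate}
\end{Lemma}

\begin{proof}
The Mumford-Tate group of $H$ is the preimage in ${\rm GSpin}(T_\Q)$ of the Hodge group of $T$. Its Lie algebra generates a subalgebra $\EE$ of the even Clifford algebra $C^+(T_\Q)$. The algebras $\EE$ and $\End^0(A)$ are mutual commutants. So they have the same centre and the same local indices.

By Zarhin \cite{Z}, the Hodge endomorphisms of $T_\Q$ form a CM-field or a totally real field $E$, and the adjoint involution is complex conjugation. In the totally real case, the Hodge group is $\Res_{E/\Q}SO(T_\Q/E)$. Write $T_\C=\bigoplus_\sigma T_\sigma$ according to the embeddings of $E$.

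Let $E$ be a CM-field. Summing the $T_\sigma$ over a CM-type gives a maximal isotropic subspace $W$. The Hodge group preserves $W$ and $\bar W$. The product of a basis of $W$ then spans a line in $H_\C$ which is stable under the Mumford-Tate group. So $\EE$ has a commutative simple factor, and (1) holds.

Let $E$ be totally real. Then $\EE\otimes\C=\bigotimes_\sigma C^+(T_\sigma)$, compatibly with the Galois action. Thus $\EE$ is the corestriction to $\Q$ of the $E$-algebra $C^+(T_\Q/E)$, as in van Geemen \cite{vG}. If $\dim_ET_\Q$ is odd, then $\EE$ is central simple, and (2) holds.

If $\dim_ET_\Q$ is even, then $C^+(T_\Q/E)$ is the tensor product of a quadratic \'etale algebra and a central simple algebra of exponent at most $2$. So $\EE$ is the tensor product of an \'etale $\Q$-algebra and a central simple $\Q$-algebra of exponent at most $2$. This bounds the local indices. The product $z$ of an orthogonal basis of $T_\Q$ is proportional to the product of the corresponding elements of the $C^+(T_\sigma)$. Those elements are central in $C^+(T_\sigma)$, so $z$ lies in the centre of $\EE$. Up to sign, squares and powers of $2$, we have $z^2=\disc T$. So (3) holds.
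\end{proof}

Let $\ell$ be large. In case (1), some $d_a$ equals $1$. In case (2) the same is true by (c). In case (3), $s$ is even because the centre is unramified at $\ell$, while $d_a\leq2$. In all cases Lemma \ref{L:index} gives $s=0$. This proves Theorem \ref{T:K3} (i).

\section{Brauer groups}\label{s:Br}

We continue to assume (I) and prove Theorem \ref{T:K3} (ii). Let $T=T_\ell(A)$, $M=\End(T)$ and $\OO=M^\Gamma$. We consider the group
\[
Q_\ell(A)=\big((M/\OO)\otimes\Q_\ell/\Z_\ell\big)^\Gamma.
\]

\begin{Lemma}\label{L:Br}
The group $Q_\ell(A)$ is killed by $\ell^k$ for a bounded $k$. It vanishes for large $\ell$.
\end{Lemma}

\begin{proof}
We use $\Lambda,\Lambda',T'$ and $e$ from section \ref{s:ring}. Let $\pi$ be the orthogonal projection onto $\OO_\Q^\perp$ for the trace form. By (a), (b) and (\ref{eq:disc}), there is a bounded $b$ with $\ell^b\pi(M)\subset M$.

Let $m\in M_\Q$ represent an element of $Q_\ell(A)$. Then $m'=\ell^b\pi(m)$ is invariant modulo $M$. It thus defines a $\Lambda$-linear map $f:\ell^eT'\to V_\ell(A)/T'$. The map $\ell^ef$ is $\Lambda'$-linear. Lattices over $\Lambda'$ are projective, so $\ell^ef$ lifts to some $o\in\OO_\Q$. Then $\ell^{2e}(\ell^em'-o)\in M$. Hence $k=3e+b$ will do, by Lemma \ref{L:e}.

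For large $\ell$, the order $\Lambda$ is maximal by Lemma \ref{L:e}, and its centre is unramified by (b). Projectivity gives $\OO/\ell=\End_\Gamma(T/\ell)$. Let $m\in\End(T/\ell)$ be such that $c(\gamma)=\gamma m\gamma^{-1}-m$ is $\Gamma$-linear for every $\gamma\in\Gamma$. We must show that $c=0$.

After an unramified extension of $\Z_\ell$, the order $\Lambda$ becomes hereditary in a product of matrix algebras. Then $T/\ell$ is a direct sum of projective uniserial $\Lambda/\ell$-modules, each without repeated composition factors \cite[\S 39]{Re}. We may assume that $m$ maps one such summand $P$ to another one $P'$. The space $\Hom_\Gamma(P,P')$ has dimension at most one. If it is zero, we are done. Otherwise let $\varphi$ span it, with kernel $Q$ and image $S$, and write $c(\gamma)=f(\gamma)\varphi$.

The maps $Q\to P'$ and $P\to P'/S$ induced by $m$ are $\Gamma$-linear. The first vanishes because the socle of $P'$ occurs in $S$, hence not in $Q$. The second vanishes because the head of $P$ occurs in $S$, hence not in $P'/S$. So $m=m_0\varphi$ with $m_0\in\End(S)$, and
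\[
\gamma m_0\gamma^{-1}-m_0=f(\gamma)\,{\rm id}_S.
\]
Since $\dim S\leq2g<\ell$, taking traces gives $f=0$.
\end{proof}

To bound $\Br(\bar A)^\Gamma$, we may assume that all endomorphisms of $\bar A$ are defined over $K$. The $\ell$-primary part of $\Br(\bar A)$ is
\[
\big(H^2(\bar A,\Z_\ell(1))/\NS(\bar A)\otimes\Z_\ell\big)\otimes\Q_\ell/\Z_\ell .
\]
By Theorem \ref{T:F}, $\NS(\bar A)\otimes\Z_\ell$ is the module of invariants. The module $H^2(\bar A,\Z_\ell(1))$ consists of the alternating forms on $T$. It embeds into $\Hom(T_\ell(A),T_\ell(A^\vee))$, a direct summand of $\End(T_\ell(A\times A^\vee))$. Antisymmetrisation gives an equivariant map back, and the composite is multiplication by $2$.

Lemma \ref{L:Br} for $A\times A^\vee$ therefore bounds the exponent of $\Br(\bar A)^\Gamma$. Its order is bounded too, since the group embeds into $(\Q/\Z)^{g(2g-1)}$.

By \cite{OSZ}, this bound for abelian varieties implies a bound for $\Br(\bar X)^\Gamma$ in terms of $d$ and the lattice $\NS(\bar X)$. Section \ref{s:K3} leaves finitely many such lattices. This finishes the proof of Theorem \ref{T:K3}.

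\section{Factors of type IV}

We set out to measure uniform isogeny bounds against Coleman's conjecture. With polarisations, or without type IV, the two are equivalent. In general, Theorem \ref{T:main} reduces the difference between (I) and (C) to the following problem:

\begin{Question}
Assume \Cb. Are the primes bounded at which a factor of $\End^0(A)$ of type IV ramifies?
\end{Question}

The class numbers of section \ref{s:alg} do not detect these primes. Tensoring a factor of type IV with a quaternion algebra leaves its centre a CM-field. By Eichler's theorem, its maximal orders then have the class number of the centre, whatever the Hasse invariants are. In contrast, every ramified prime contributes to the lower bound of Proposition \ref{P:mass}.

\begin{thebibliography}{BFGR}\small

\bibitem[BP]{BP} A.~Borel, G.~Prasad, \emph{Finiteness theorems for discrete subgroups of bounded covolume in semi-simple groups}, Publ. Math. IH\'ES {\bf 69} (1989).

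\bibitem[BFGR]{BFGR} N.~Bruin, E.~V.~Flynn, J.~Gonz\'alez, V.~Rotger, \emph{On finiteness conjectures for endomorphism algebras of abelian surfaces}, Math. Proc. Cambridge Philos. Soc. {\bf 141} (2006).

\bibitem[F]{F} G.~Faltings, \emph{Endlichkeitss\"atze f\"ur abelsche Variet\"aten \"uber Zahlk\"orpern}, Invent. Math. {\bf 73} (1983).

\bibitem[GR]{GR} \'E.~Gaudron, G.~R\'emond, \emph{Nouveaux th\'eor\`emes d'isog\'enies}, M\'em. Soc. Math. Fr. {\bf 176} (2023).

\bibitem[vG]{vG} B.~van Geemen, \emph{Real multiplication on K3 surfaces and Kuga-Satake varieties}, Michigan Math. J. {\bf 56} (2008).

\bibitem[H]{H} E.~W.~Howe, \emph{Isogeny classes of abelian varieties with no principal polarizations}, arXiv:math/0002232.

\bibitem[Ke]{Ke} M.~A.~Kenku, \emph{On the number of $\Q$-isomorphism classes of elliptic curves in each $\Q$-isogeny class}, J. Number Theory {\bf 15} (1982).

\bibitem[Ko]{Ko} R.~Kottwitz, \emph{Tamagawa numbers}, Ann. of Math. {\bf 127} (1988).

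\bibitem[L]{L} H.~Lange, \emph{Principal polarizations on products of elliptic curves}, arXiv:math/0508458.

\bibitem[LT]{LT} M.~Lipnowski, J.~Tsimerman, \emph{How large is $A_g(\F_q)$?}, Duke Math. J. {\bf 167} (2018).

\bibitem[MP]{MP} K.~Madapusi Pera, \emph{The Tate conjecture for K3 surfaces in odd characteristic}, Invent. Math. {\bf 201} (2015).

\bibitem[NN]{NN} M.~S.~Narasimhan, M.~V.~Nori, \emph{Polarisations on an abelian variety}, Proc. Indian Acad. Sci. Math. Sci. {\bf 90} (1981).

\bibitem[Oe]{Oe} J.~Oesterl\'e, \emph{R\'eduction modulo $p^n$ des sous-ensembles analytiques ferm\'es de $\Z_p^N$}, Invent. Math. {\bf 66} (1982).

\bibitem[OS]{OS} M.~Orr, A.~N.~Skorobogatov, \emph{Finiteness theorems for K3 surfaces and abelian varieties of CM type}, Compos. Math. {\bf 154} (2018).

\bibitem[OSZ]{OSZ} M.~Orr, A.~N.~Skorobogatov, Yu.~G.~Zarhin, \emph{On uniformity conjectures for abelian varieties and K3 surfaces}, Amer. J. Math. {\bf 143} (2021), arXiv:1809.01440.

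\bibitem[Re]{Re} I.~Reiner, \emph{Maximal orders}, Academic Press (1975).

\bibitem[R]{R} G.~R\'emond, \emph{Conjectures uniformes sur les vari\'et\'es ab\'eliennes}, Q. J. Math. {\bf 69} (2018).

\bibitem[Sha]{Sha} I.~R.~Shafarevich, \emph{On the arithmetic of singular K3-surfaces}, in: Algebra and analysis (Kazan, 1994), de Gruyter (1996).

\bibitem[She]{She} Y.~She, \emph{The unpolarized Shafarevich conjecture for K3 surfaces}, arXiv:1705.09038.

\bibitem[Shi]{Shi} G.~Shimura, \emph{On analytic families of polarized abelian varieties and automorphic functions}, Ann. of Math. {\bf 78} (1963).

\bibitem[Si]{Si} A.~Silverberg, \emph{Fields of definition for homomorphisms of abelian varieties}, J. Pure Appl. Algebra {\bf 77} (1992).

\bibitem[St]{St} H.~M.~Stark, \emph{Some effective cases of the Brauer-Siegel theorem}, Invent. Math. {\bf 23} (1974).

\bibitem[SU]{SU} \emph{On Serre's uniformity question and the Bombieri-Lang conjecture}, preprint (2026), arXiv:2612.13015.

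\bibitem[VA]{VA} A.~V\'arilly-Alvarado, \emph{Arithmetic of K3 surfaces}, in: Geometry over nonclosed fields, Springer (2017).

\bibitem[V]{V} J.~Voight, \emph{Quaternion algebras}, Graduate Texts in Math. {\bf 288}, Springer (2021).

\bibitem[W]{W} A.~Weil, \emph{Adeles and algebraic groups}, Progress in Math. {\bf 23}, Birkh\"auser (1982).

\bibitem[Z]{Z} Yu.~G.~Zarhin, \emph{Hodge groups of K3 surfaces}, J. Reine Angew. Math. {\bf 341} (1983).

\end{thebibliography}

\end{document}
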